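\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{definition}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\h}{\mathbb{H}^2_{\mathbb{C}}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\Mod}{\mathrm{Mod}(\Sigma_g)}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ad}{\mathrm{Ad}}

\title{Integrable and ergodic regions for representations\\ of surface groups in $\mathrm{PU}(2,1)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
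Let $\Gamma_g$ be a closed orientable surface group of genus $g\geqslant2$. For $\mathrm{PSL}_2(\R)$ and $\mathrm{PSL}_2(\C)$, Goldman conjectured that the mapping class group acts properly on one part of the character variety and ergodically on the rest of each component. We prove that the corresponding statement for $\mathrm{PU}(2,1)$ is false in every genus and in every non-maximal component. Each such component contains an open set of recurrent characters on which the action is integrable: its ergodic components are locally finite unions of tori. We also prove that every component whose Toledo invariant satisfies $|\tau|<2g-6$ contains an open set on which the action is ergodic.
\end{abstract}

\tableofcontents

\section*{Introduction}

Let $\Sigma_g$ be a closed oriented surface of genus $g\geqslant2$, with fundamental group $\Gamma_g$. The mapping class group $\Mod$, which has index two in $\mathrm{Out}(\Gamma_g)$, acts on the character variety $\X(\Gamma_g,G)$ of any semisimple Lie group $G$ and preserves Goldman's symplectic form. Two opposite behaviours are classical. On the Fricke space the action is properly discontinuous. When $G$ is compact, it is ergodic on each component, by Goldman \cite{Gol97} and Pickrell--Xia \cite{PX}.\\

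Goldman \cite{Gol06} conjectured that nothing else happens when $G$ is $\mathrm{PSL}_2(\R)$ or $\mathrm{PSL}_2(\C)$: outside the convex cocompact characters, the action should be ergodic on each component. For $\mathrm{PSL}_2(\R)$, Marché and Wolff \cite{MW} proved that one elliptic simple closed curve is enough. The characters having such a curve form a single ergodic piece in each non-extremal component, except for Euler number zero in genus two, where they form two. Wan \cite{Wan} and Lin \cite{Lin} have recently taken up the remaining characters. We refer to \cite{CMS} for a survey.\\

We are interested in $G=\mathrm{PU}(2,1)$. The components $\X_\tau$ of the character variety are indexed by the Toledo invariant $\tau\in\frac23\Z$, with $|\tau|\leqslant2g-2$ \cite{Xia}. The two maximal components consist of convex cocompact representations \cite{Tol}, and the action on them is proper. Remfort-Aurat \cite{RA} showed that the simple-stable representations, an analogue of Minsky's primitive-stable ones \cite{Min}, form a domain of discontinuity which is strictly larger than the convex cocompact locus. Results of the same kind are due to Tholozan--Wang \cite{TW} in higher rank, to Minsky--Wang \cite{MiW} for $\mathbb{H}^n_\R$ with $n\geqslant4$, and to Lawton--Maloni--Palesi \cite{LMP} for the one-holed torus and $\mathrm{SU}(2,1)$.\\

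These results enlarge the proper part of the action. The natural form of Goldman's conjecture for $\mathrm{PU}(2,1)$ is then that the action becomes ergodic once \emph{all} domains of discontinuity have been removed. Our main theorem disproves this on every component where there is something to disprove. We write $\X^*_\tau$ for the set of irreducible characters in $\X_\tau$.

\begin{main}\label{A}
Let $g\geqslant2$ and let $\tau\in\frac23\Z$ satisfy $|\tau|<2g-2$. There are an integer $k\in\{2,3,4\}$ and a non-empty, open, $\Mod$-invariant set $\mathcal U\subset\X^*_\tau$ with the following properties.
\begin{enumerate}[label=\arabic*)]
\item Each $\rho\in\mathcal U$ sends exactly $k$ simple closed curves to non-loxodromic isometries. These curves are disjoint and their images are regular elliptic.
\item Each point of $\mathcal U$ is recurrent under a Dehn twist. In particular, $\mathcal U$ meets no domain of discontinuity.
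\item The set $\mathcal U$ is partitioned, with Hausdorff quotient, into invariant sets, each of which is a locally finite union of tori of dimension at most $2k$.
\item These sets are the ergodic components of the action on $\mathcal U$. For almost every $\rho$, the set containing $\rho$ is the closure of its orbit in $\mathcal U$, and its tori have dimension $2k$.
\end{enumerate}
\end{main}

Since $\X^*_\tau$ has dimension $16(g-1)>2k$, all these ergodic components have measure zero. So the complement in $\X_\tau$ of all domains of discontinuity is not ergodic, and it is not even a countable union of ergodic sets. The first integrals are visible: by 1), the traces of the elliptic curves give invariant analytic functions on $\mathcal U$. In particular, the theorem of Marché and Wolff fails for $\mathrm{PU}(2,1)$ in every non-maximal component.\\

Ergodicity does occur elsewhere in the same components.

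\begin{main}\label{B}
If $|\tau|<2g-6$, then $\X^*_\tau$ contains a non-empty, open, $\Mod$-invariant set on which the action is ergodic.
\end{main}

Convex cocompact representations exist whenever $\tau$ is an even integer \cite{GKL}. For even $\tau$ with $|\tau|<2g-6$, a single connected component therefore contains three open sets on which the action is respectively proper, integrable and ergodic. We do not obtain the ergodic decomposition of a whole component, and our results do not decide the conjecture for $\mathrm{PSL}_2(\C)$.\\

To prove Theorem \ref{A}, we pinch a multicurve and develop each complementary piece, as a hyperbolic cone surface, into a totally geodesic plane of $\h$. At a node the two planes cross at a definite angle, and twisting along the pinched curve cannot make them tangent. If one of the two cone angles at each node is very small, all the other simple closed curves become uniform quasi-geodesics, and this persists under perturbation.

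Gluing holomorphic pieces to antiholomorphic ones goes back to Goldman--Kapovich--Leeb \cite{GKL}, who glue along cusps. The perturbation argument is a relative version of the one used in \cite{Min}. The passage from Dehn twists to torus actions, used for both theorems, is the method of Goldman \cite{Gol97} and Goldman--Xia \cite{GX}.\\

\textbf{Organization of the paper.} Section 1 contains background material. In Section 2 we describe the action of Dehn twists along elliptic curves. In Section 3 we build a nodal representation in each non-maximal component, and in Section 4 we control the simple closed curves for all nearby representations. Theorems \ref{A} and \ref{B} are proved in Sections 5 and 6.

\section{Preliminaries}

From now on $G=\mathrm{PU}(2,1)$, and $\g$ is its Lie algebra. Simple closed curves are essential and are considered up to isotopy.

\subsection{Complex hyperbolic plane}

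We follow \cite{Gol99}. Points of $\h$ are represented by vectors of $\C^{2,1}$ with $\langle z,z\rangle=-1$, and
$$\cosh\frac{d(z,w)}2=|\langle z,w\rangle|.$$
The point at distance $s$ from $z$ in the direction of a unit vector $u\in z^\perp$ is $\cosh(s/2)z+\sinh(s/2)u$. Complex lines have curvature $-1$ and real planes have curvature $-1/4$.\\

A regular elliptic isometry $A$ has a unique fixed point $p\in\h$. Its derivative there has eigenvalues $e^{2\pi i\alpha}$ and $e^{2\pi i\beta}$ with $0<\alpha<\beta<1$. We call $\alpha,\beta$ the \textit{rotation numbers} of $A$. The eigendirections are tangent to two orthogonal complex lines, the \textit{axes} of $A$. The elements of $G$ which fix $p$ and preserve each axis form a torus $T(A)\simeq(\R/\Z)^2$, in which $A$ is the point $(\alpha,\beta)$. Regular elliptic elements form an open subset of $G$, on which all these objects vary analytically.

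A rotation of a real plane through an angle $2\pi y$, with $0<y<1/2$, extends to a regular elliptic isometry with rotation numbers $y$ and $1-y$. If $u,v$ are unit vectors at its fixed point, tangent to the real plane and to an axis, then $|\langle u,v\rangle|=1/\sqrt2$.\\

We will use the local-to-global principle for quasi-geodesics.

\begin{thm}[{\cite[Chapter 3]{CDP}}]\label{ltg}
For every $K\geqslant0$ there are $R>0$ and $L\geqslant1$ with the following property. Let $\sigma$ be a path in $\h$ such that $\bigl|d(\sigma(s),\sigma(t))-|s-t|\bigr|\leqslant K$ whenever $|s-t|\leqslant R$. Then, for all $s,t$,
$$L^{-1}|s-t|-L\leqslant d(\sigma(s),\sigma(t))\leqslant L|s-t|+L.$$
\end{thm}

\subsection{The character variety}

Let $\X^*$ be the set of conjugacy classes of representations $\Gamma_g\to G$ which preserve no proper non-zero subspace of $\C^{2,1}$. It is a real analytic symplectic orbifold of dimension $16(g-1)$ \cite{Gol84}. All measure-theoretic statements refer to its symplectic volume. The Toledo invariant is
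$$\tau(\rho)=\frac1{2\pi}\int_{\Sigma_g}f^*\omega,$$
where $f$ is a $\rho$-equivariant map to $\h$ and $\omega$ is the Kähler form. This form restricts to the area form on complex lines and vanishes on real planes.

\begin{thm}[Li \cite{Li}]\label{Li}
The variety $\Hom(\Gamma_g,\mathrm{PSL}_3(\C))$ has three irreducible components. They are distinguished by the obstruction to lifting to $\mathrm{SL}_3(\C)$.
\end{thm}

\begin{lem}\label{generic}
Let $a,b\in\Gamma_g$ be standard generators of a handle. For all $\rho$ in an open subset of $\X^*$ of full measure, the group generated by $\rho(a)$ and $\rho(bab^{-1})$ acts absolutely irreducibly on $\g$. In particular, its centralizer is finite.
\end{lem}

\begin{proof}
The condition is Zariski open. An irreducible representation in $G$ is a smooth point of $\Hom(\Gamma_g,\mathrm{PSL}_3(\C))$, and its neighbourhoods in $\Hom(\Gamma_g,G)$ are Zariski dense in one of the three components. So it suffices to realize the condition once in each component. Choose $A,B\in\mathrm{SU}(3)$ such that $A$ and $BAB^{-1}$ generate a dense subgroup. Every element of $\mathrm{SU}(3)$ is a commutator, so on a second handle we can make the product of the two commutators equal to any central element.
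\end{proof}

\section{Dehn twists along elliptic curves}

Let $C=\{c_1,\dots,c_k\}$ be an oriented multicurve. Cutting $\Sigma_g$ along $C$ gives compact surfaces, called \textit{pieces}. We denote by $D_C\simeq\Z^k$ the group generated by the Dehn twists along the $c_i$.\\

Suppose that each $\rho(c_i)$ is regular elliptic, with rotation numbers $\alpha_i,\beta_i$. We can cut the flat bundle of $\rho$ along $c_i$ and glue it back by an element of $T(\rho(c_i))$. This defines an action of the torus $\T_C=(\R/\Z)^{2k}$. Let $E_C$ be the set of such characters whose $\T_C$-orbit lies in $\X^*$. It is open, because $\T_C$ is compact.

By Goldman \cite{Gol86}, the action on $E_C$ is generated by the Hamiltonian vector fields of the functions $\alpha_i$ and $\beta_i$. The Dehn twist along $c_i$ acts on $\rho$ as the element $\pm(\alpha_i,\beta_i)$ of the $i$-th factor.

\begin{prop}\label{twist}
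Suppose that every piece has positive genus or contains both sides of some $c_i$. For almost every $\rho\in E_C$, the torus $\T_C\rho$ has dimension $2k$ and $D_C\rho$ is dense in it. Every $D_C$-invariant measurable function on $E_C$ is $\T_C$-invariant almost everywhere.
\end{prop}

\begin{proof}
The fundamental group of each piece contains a pair $a,bab^{-1}$ as in Lemma \ref{generic}. So, on an open set of full measure, the holonomy of each piece has finite centralizer. An isomorphism between the flat bundles of $\rho$ and $t\cdot\rho$ restricts on each piece to an element of this centralizer. Hence the stabilizer of $\rho$ in $\T_C$ is finite.

At such a point the Hamiltonian vector fields of the $\alpha_i,\beta_i$ are independent, and so are their differentials. The numbers $1,\alpha_i,\beta_i$ are therefore rationally independent for almost every $\rho$. Then $D_C$ acts on $\T_C\rho$ through a dense group of translations, hence ergodically. The last assertion follows from Fubini's theorem.
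\end{proof}

\section{Nodal representations}

In this section we construct one special representation in each non-maximal component. The boundary circles of the pieces will be called \textit{sides}. Each curve of $C$ has two sides, and we write $\bar h$ for the side opposite to $h$. For a piece $Y$ we set $m(Y)=-\chi(Y)$.

\subsection{Cone metrics}

Collapse each side $h$ of a piece $Y$ to a point. A \textit{cone metric with angles $(y_h)$} is a hyperbolic metric on the resulting closed surface with cone angle $2\pi y_h$ at $h$. Its area is $2\pi\bigl(m(Y)-\sum y_h\bigr)$. We always assume $0<y_h<1/2$.

\begin{lem}\label{collar}
Let $Q$ be a compact set of vectors $(y_h)$ with $0\leqslant y_h<1/2$ and $\sum y_h<m(Y)$. For those $y\in Q$ with positive coordinates, one can choose cone metrics with the following property. Every geodesic segment from $h$ to a cone point has length at least $r_h(y)$, where $r_h\geqslant d_0$ for some constant $d_0>0$, and $r_h\to\infty$ uniformly as $y_h\to0$.
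\end{lem}

\begin{proof}
Cut $Y$ into pairs of pants and give length $1$ to the cutting curves. Realize each pair of pants by doubling a convex polygon along three of its sides. This polygon is a right-angled hexagon in which the side corresponding to a cone point $h$ is replaced by a vertex of angle $\pi y_h$. Such polygons exist and depend continuously on $y\in Q$, the value $y_h=0$ giving an ideal vertex. Let $r_h$ be the distance from the vertex $h$ to the sides of its polygon which do not contain it. The open disc of radius $r_h$ about $h$ is an embedded cone containing no other cone point, and the assertions follow.
\end{proof}

The next fact is standard for cone angles smaller than $\pi$, see \cite{TWZ}.

\begin{lem}\label{straight}
Every non-peripheral simple closed curve in $Y$ is homotopic to a closed geodesic which avoids the cone points. Every essential simple arc in $Y$ is homotopic to a geodesic segment between cone points whose interior avoids the cone points.
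\end{lem}

The reason is that a shortest representative which passes through a cone point turns around it by at least $\pi$. This exceeds the total angle, and forces an essential self-crossing.

\subsection{Representations of a piece}

We orient the loop around a cone point counterclockwise.

\begin{lem}\label{piece}
Fix a cone metric on $Y$ and a sign $s=\pm1$, and put $x_h=sy_h$. Let $(b_h)$ be real numbers such that
$$\sum_h(x_h-2b_h)\equiv m(Y)\pmod 2.$$
Then there are a representation of $\pi_1(Y)$ in the stabilizer of a complex line and an equivariant developing map to this line, with the following properties. The map preserves or reverses orientation according to $s$. The loop around $h$ fixes the image of the cone point, and rotates the tangent and normal directions by $2\pi x_h$ and $2\pi b_h$.
\end{lem}

\begin{proof}
By complex conjugation we may take $s=1$. We identify the stabilizer of the line with $\mathrm{U}(1,1)$, acting trivially on the polar vector. Choose a standard presentation of $\pi_1(Y)$, and lift the holonomies of the handle generators to matrices $A_i,B_i\in\mathrm{SU}(1,1)$. Lift the rotation at $h$ to the matrix $C_h\in\mathrm{SU}(1,1)$ with eigenvalue $e^{-i\pi y_h}$ on the fixed point. The relative Euler number of a cone surface is $\chi(Y)$, and a full turn lifts to $-I$. Hence
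$$\prod_i[A_i,B_i]\prod_hC_h=(-1)^{m(Y)}I.$$
Multiply $C_h$ by the scalar $e^{i\pi(y_h-2b_h)}$. By hypothesis the product becomes $I$, so we obtain a representation in $\mathrm{U}(1,1)$. The action on the line is unchanged. The new eigenvalue on the fixed point is $e^{-2\pi ib_h}$, so the normal direction is rotated by $2\pi b_h$.
\end{proof}

\subsection{Gluing the pieces}

Declare each piece to be \textit{positive}, \textit{negative} or \textit{real}; pieces of the first two kinds are called \textit{complex}. Choose a cone metric on each piece. Put $x_h=-y_h$ on negative pieces and $x_h=y_h$ on the others. We require that:
\begin{enumerate}[label=(\roman*)]
\item $x_h+x_{\bar h}\neq0$ for every side $h$;
\item if $h$ lies on a real piece, then $\bar h$ lies on a positive piece and $y_{\bar h}=y_h$;
\item for every complex piece $Y$, we have $\sum_{h\subset Y}(x_h+2x_{\bar h})\equiv m(Y)\pmod2$.
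\end{enumerate}

On a complex piece, apply Lemma \ref{piece} with $b_h=-x_{\bar h}$; this is allowed by (iii). On a real piece, multiply lengths by $2$ and develop into a real plane. In both cases the loop around $h$ has rotation numbers $x_h$ and $-x_{\bar h}$ modulo $1$. It is regular elliptic by (i), and it is conjugate to the inverse of the loop around $\bar h$. So the representations of the pieces can be glued into a representation $\rho_0$ of $\Gamma_g$. We call it \textit{nodal}. The different choices of gluing form one $\T_C$-orbit.

Where two complex pieces are glued, their complex lines are the two axes of the holonomy of the curve, so they are orthogonal. Where a real piece is glued, the complex line on the other side is an axis.

The developing maps fit together into an equivariant map which collapses the lifts of $C$. Therefore
\begin{equation}\label{toledo}
\tau(\rho_0)=\sum_{Y\text{ positive}}m(Y)-\sum_{Y\text{ negative}}m(Y)-\sum_{h\text{ on a complex piece}}x_h.
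\end{equation}

\subsection{Choice of the angles}

Call a curve of $C$ a \textit{loop} if its two sides lie on the same piece, and a \textit{bridge} otherwise.

\begin{prop}\label{model}
Let $\tau=2g-2-\frac23j$ with $1\leqslant j\leqslant3g-3$. There is a multicurve $C$ with $k\in\{2,3,4\}$ components such that, for all small $\varepsilon>0$, there is a nodal representation $\rho_0$ with Toledo invariant $\tau$ and the following properties.
\begin{enumerate}[label=\arabic*)]
\item Each side is either \textit{small}, with $y_h=\varepsilon$, or \textit{large}, with $y_h$ converging to a point of $(0,1/2)$ as $\varepsilon\to0$. On each piece the limiting angles have sum less than $m(Y)$.
\item Each curve has a small side. A curve which bounds a real piece has two.
\item Each complex piece has a loop, each real piece has genus one, and $\rho_0\in E_C$.
\end{enumerate}
\end{prop}

\begin{proof}
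We use a positive piece $A$ and at most one other piece $B$.
\begin{itemize}
\item If $j=1$, there is no piece $B$.
\item If $j=2$, the piece $B$ is a real one-holed torus.
\item If $j\geqslant3$, write $j=3m+e$ with $e\in\{-1,0,1\}$, so that $1\leqslant m\leqslant g-1$. The piece $B$ is negative, with $m(B)=m$ and $m(A)=2g-2-m$. There is one bridge if $m$ is odd and two if $m$ is even.
\end{itemize}
Except for the bridge in the case $j=2$, every curve has one large side. The table lists the curves by the limiting angle of that side. Its last two columns give the values at $\varepsilon=0$ of
$$a=\sum_{h\subset A}(x_h+2x_{\bar h}),\qquad b=-\sum_{h\subset B}(x_h+2x_{\bar h}).$$
\begin{center}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{l|l|l|l|c|c}
case & bridges & loops on $A$ & loops on $B$ & $a$ & $b$\\ \hline
$j=1$ & none & $\frac13,\ \frac13$ & & $2$ & \\
$j=2$ & one, both sides small & $\frac13$ & none & $1$ & \\
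$m$ odd, $e=0$ & $\frac18$ on $A$ & $\frac7{24}$ & $\frac5{12}$ & $1$ & $1$\\
$m$ odd, $e=1$ & $\frac18$ on $A$ & $\frac{23}{48},\ \frac{23}{48}$ & $\frac5{12}$ & $3$ & $1$\\
$m$ even, $e=0$ & $\frac13$ on $A$, $\frac13$ on $B$ & $\frac19$ & $\frac19$ & $0$ & $0$\\
$m$ even, $e=1$ & $\frac13$ and $\frac13$ on $A$ & $\frac49$ & $\frac49$ & $2$ & $0$
\end{tabular}
\end{center}
For $e=-1$, use the row with $e=1$ and exchange the curves and angles of $A$ and $B$, keeping $A$ positive. This exchanges $a$ and $b$.

These multicurves exist. Each side of the bridges has genus at least one, which leaves room for one loop. When $m$ is odd and $e=\pm1$, one side needs two loops, that is, Euler characteristic at most $-3$. For $e=1$ we have $m\leqslant g-2$, so $m(A)\geqslant g\geqslant3$. For $e=-1$ we have $m\geqslant3$, since $j\geqslant3$. Properties 1) and 2) are read from the table.

The integers $a$ and $b$ have the parities required by (iii). Giving the value $\varepsilon$ to the small angles changes them by $O(\varepsilon)$. We restore their values by adjusting the large angle of one loop on each complex piece, which affects only the sum of that piece. Conditions (i)--(iii) then hold.

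The last sum in (\ref{toledo}) equals $a/3$ if $j\leqslant2$, and $(a-b)/3=2e/3$ otherwise. So $\tau(\rho_0)$ is $2g-2-\frac23$ for $j=1$, it is $2g-3-\frac13$ for $j=2$, and it is $2g-2-2m-\frac23e$ for $j\geqslant3$. In each case it equals $\tau$.

It remains to see that every nodal representation with these data is irreducible. The group of $A$ contains rotations of its complex line about two distinct points. Its only proper non-zero invariant subspaces are therefore the plane spanned by this line and the polar line. Crossing a loop of $A$ gives a conjugate subgroup which preserves a different complex line. The two subgroups have no common invariant subspace of dimension one or two.
\end{proof}

\section{Simple closed curves near a nodal representation}

We fix the data of Proposition \ref{model} and use the metrics of Lemma \ref{collar}. The constant $d_0$ does not depend on $\varepsilon$.

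\subsection{Admissible paths}

Let $Z$ be the space obtained from the universal cover of $\Sigma_g$ by collapsing each lift of a curve of $C$ to a point, called a \textit{node}. It is a union of \textit{sheets}, which are the completed universal covers of the punctured cone surfaces. Each node lies on two sheets, and its stabilizer is generated by a conjugate of some $c_i$. The developing maps give a $\rho_0$-equivariant map $f_0:Z\to\h$.

A unit speed path in $Z$ is \textit{admissible} if it is geodesic away from the nodes and changes sheet each time it passes through a node. By Lemma \ref{straight}, an essential simple arc in a piece is represented by an admissible segment between two nodes. Moreover, every simple element $\gamma\in\Gamma_g$ which does not represent a curve of $C$ translates a bi-infinite admissible path. To see this, put the curve in minimal position with $C$ and straighten its arcs, or straighten the curve itself if it misses $C$.\\

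Fix a geodesic triangulation of each cone surface whose vertices are the cone points, and lift it to $Z$.

\begin{lem}\label{chain}
For every $R$ there is $N$ such that each geodesic segment of length at most $R$ in a sheet, with no node in its interior, lies in a chain of at most $N$ triangles, each sharing an edge with the next.
\end{lem}

\begin{proof}
Take small disjoint discs of equal radius about the nodes. Outside them the triangulation is locally finite and cocompact. The segment meets a bounded number of discs. In each of them it turns by less than $\pi$ about the node, so it crosses a bounded number of edges.
\end{proof}

For a representation $\rho$ sending the curves of $C$ to regular elliptic elements, we define an equivariant map $f_\rho:Z\to\h$. A node goes to the fixed point of the image of its stabilizer. An edge goes to a geodesic segment, parametrized proportionally to length. On each triangle we extend by geodesic coning from an equivariantly chosen vertex. Then $f_{\rho_0}=f_0$, and $f_\rho$ depends continuously on $\rho$, uniformly on finite unions of triangles.

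\subsection{Broken geodesics}

\begin{lem}\label{broken}
There is a constant $K_0$, depending only on $d_0$, such that the following hold.
\begin{enumerate}[label=\arabic*)]
\item If two segments of lengths $s,t$ leave a point in unit directions $u,v$ with $|\langle u,v\rangle|\leqslant1/\sqrt2$, their other endpoints are at distance at least $s+t-K_0$.
\item Let $p,q$ be points at distance $d\geqslant d_0$. If two segments of lengths $s,t$ leave $p$ and $q$ orthogonally to the complex line through $p$ and $q$, their other endpoints are at distance at least $s+d+t-K_0$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $z,w$ be the endpoints. In the first case,
$$|\langle z,w\rangle|\geqslant\bigl(1-\tfrac1{\sqrt2}\bigr)\cosh\tfrac s2\cosh\tfrac t2.$$
In the second case both directions are multiples of the polar vector of the line, so
$$|\langle z,w\rangle|\geqslant\cosh\tfrac s2\cosh\tfrac d2\cosh\tfrac t2-\sinh\tfrac s2\sinh\tfrac t2\geqslant\Bigl(1-\frac1{\cosh(d_0/2)}\Bigr)\cosh\tfrac s2\cosh\tfrac d2\cosh\tfrac t2.$$
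We conclude with the inequalities $e^x/2\leqslant\cosh x\leqslant e^x$ for $x\geqslant0$.
\end{proof}

\subsection{Stability}

Let $R$ and $L$ be the constants of Theorem \ref{ltg} for $K=K_0+1$. We now fix $\varepsilon$ so small that $r_h>R$ for every small side $h$.

\begin{prop}\label{stable}
There is an open $\T_C$-invariant neighbourhood $W$ of $\rho_0$ in $E_C\cap\X_\tau$ such that, for every $\rho\in W$ and every admissible path $\sigma$, the path $f_\rho\circ\sigma$ satisfies the conclusion of Theorem \ref{ltg}.
\end{prop}

\begin{proof}
Let $\sigma$ be an admissible path of length at most $R$. If it contains two consecutive nodes, the segment between them has length in $[d_0,R]$, so it leaves both nodes through large sides. Since each curve has a small side, $\sigma$ cannot contain three nodes. If it contains two, only complex pieces meet at these nodes, by property 2) of Proposition \ref{model}.

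Write $\sigma=\sigma_1\sigma_2\sigma_3$, where each $\sigma_i$ lies in one sheet and $\sigma_1,\sigma_3$ may be trivial. By Lemma \ref{chain}, after translating by $\Gamma_g$ we may assume that $\sigma_2$ lies in a fixed finite union of triangles. Let $c$ and $c'$ generate the stabilizers of the nodes where $\sigma_2$ meets $\sigma_1$ and $\sigma_3$. They range over a finite set. The triangles at a node form finitely many orbits under its stabilizer. Using Lemma \ref{chain} again, we get
$$\sigma_1=c^{\,n}\sigma_1',\qquad\sigma_3=c'^{\,n'}\sigma_3',$$
where $\sigma_1',\sigma_2,\sigma_3'$ lie in a finite union of triangles which does not depend on $\sigma$. The integers $n,n'$ are unbounded.

The path $f_\rho\circ\sigma$ is the concatenation of $\rho(c)^nf_\rho(\sigma_1')$, $f_\rho(\sigma_2)$ and $\rho(c')^{n'}f_\rho(\sigma'_3)$. Every power of $\rho(c)$ lies in the compact torus $T(\rho(c))$, and this torus tends to $T(\rho_0(c))$ as $\rho\to\rho_0$. The same holds for $c'$. So, for $\rho$ in a neighbourhood of $\rho_0$ independent of $\sigma$, the endpoints of $f_\rho\circ\sigma$ are within $1/2$ of those of a broken geodesic
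$$t\,f_0(\sigma_1'),\quad f_0(\sigma_2),\quad t'f_0(\sigma_3'),\qquad\text{with }t\in T(\rho_0(c)),\ t'\in T(\rho_0(c')).$$
The isometries $t,t'$ fix the corners and preserve both axes at each corner. Hence this broken geodesic is a single segment or satisfies one of the hypotheses of Lemma \ref{broken}. The distance between the endpoints of $f_\rho\circ\sigma$ thus differs from the length of $\sigma$ by at most $K_0+1$, and Theorem \ref{ltg} applies.

Every point of $\T_C\rho_0$ is nodal with the same cone metrics, so the argument applies near each of them. Since $\T_C$ is compact, the union of the resulting neighbourhoods contains an invariant neighbourhood of the orbit.
\end{proof}

\section{Integrable regions}

We keep the set $W$ of Proposition \ref{stable} and determine how it meets its translates.

\begin{lem}\label{finite}
If $\rho\in W$, every simple closed curve which is not in $C$ has loxodromic image. The mapping classes $\varphi$ with $\varphi W\cap W\neq\emptyset$ preserve $C$ and lie in finitely many cosets of $D_C$.
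\end{lem}

\begin{proof}
A simple element $\gamma$ which does not represent a curve of $C$ translates a bi-infinite admissible path. So $\rho(\gamma)$ translates a quasi-geodesic, and it is loxodromic.

Suppose that $\rho$ and $\rho\circ\varphi$ both lie in $W$. For each of them, $C$ is the set of simple closed curves with elliptic image. Hence $\varphi(C)=C$, and an automorphism representing $\varphi$ permutes the nodes. Let $e=[v,w]$ be an edge of the triangulation. The nodes $\varphi v$ and $\varphi w$ are joined by the lift of a simple arc, hence by an admissible segment $e'$. By Proposition \ref{stable},
$$L^{-1}|e'|-L\leqslant d\bigl(f_\rho(\varphi v),f_\rho(\varphi w)\bigr)=d\bigl(f_{\rho\circ\varphi}(v),f_{\rho\circ\varphi}(w)\bigr)\leqslant L|e|+L.$$
So $|e'|$ is bounded, and Lemma \ref{chain} leaves finitely many possibilities for the image under $\varphi$ of each oriented edge in $\Sigma_g$. The edges cut the pieces into discs. By the Alexander method \cite[Section 2.3]{FM}, their images determine $\varphi$ up to an element of $D_C$.
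\end{proof}

We can now prove the main theorem.

\begin{proof}[Proof of Theorem \ref{A}]
Complex conjugation commutes with $\Mod$ and changes the sign of $\tau$, so we may assume $\tau\geqslant0$. Let $\mathcal U$ be the union of the translates of $W$. It is a non-empty invariant open subset of $\X^*_\tau$, and 1) follows from Lemma \ref{finite}.

The Dehn twist along $c_1$ acts on each torus $\T_C\rho\subset W$ by a translation. So every point of $W$ is recurrent under it. This proves 2).

By 1), each $\rho\in\mathcal U$ determines its multicurve $C(\rho)$, and hence a torus $\T_{C(\rho)}\rho\subset\mathcal U$. Let $\mathcal O(\rho)$ be the union of the translates of this torus. The sets $\mathcal O(\rho)$ are invariant and partition $\mathcal U$. Let $\varphi_1D_C,\dots,\varphi_rD_C$ be the cosets of Lemma \ref{finite}. Since $D_C$ preserves each $\T_C$-orbit, for $\rho\in W$ we have
$$\mathcal O(\rho)\cap W=\bigcup_{i=1}^r\varphi_i(\T_C\rho)\cap W.$$
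Thus $\mathcal O(\rho)$ is a locally finite union of tori. The same formula and the compactness of $\T_C$ show that the equivalence relation defined by the partition is closed. The saturation of an open set is open, so the quotient is Hausdorff and second countable. This proves 3).

The multicurve $C$ satisfies the hypothesis of Proposition \ref{twist}, by property 3) of Proposition \ref{model}. For almost every $\rho\in W$, the torus $\T_C\rho$ therefore has dimension $2k$ and $D_C\rho$ is dense in it. Then $\mathcal O(\rho)$ is the closure of the orbit of $\rho$ in $\mathcal U$. By the same proposition, an invariant measurable function on $\mathcal U$ agrees almost everywhere with a function on the quotient. Conversely, functions on the quotient are invariant, and countably many of them separate its points. So the sets $\mathcal O(\rho)$ are the ergodic components, which proves 4).
\end{proof}

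\section{Ergodic regions}

In this last section we look for a character with so many elliptic simple closed curves that their twist tori move it in every direction. We find it near a representation which is trivial on two handles.

\subsection{Two small handles}

Assume $|\tau|<2g-6$. Then $g-2\geqslant2$ and $\tau$ is non-maximal in genus $g-2$. By Theorem \ref{A} and Lemma \ref{generic}, there is a representation $\theta_0:\Gamma_{g-2}\to G$ with Toledo invariant $\tau$ such that $\Ad\,\theta_0$ is absolutely irreducible. Let $\pi:\Gamma_g\to\Gamma_{g-2}$ be the map obtained by collapsing two handles, with generators $a_1,b_1$ and $a_2,b_2$. It has degree one, so $\theta_0\circ\pi$ also has Toledo invariant $\tau$.

The product of the other $g-2$ commutators is a submersion at $\theta_0$. Near $\theta_0\circ\pi$, the manifold $\Hom(\Gamma_g,G)$ thus has coordinates
$$(\theta,X)\in\Hom(\Gamma_{g-2},G)\times\g^4,\qquad X=(A_1,B_1,A_2,B_2),$$
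such that $\rho_{\theta,X}(a_i)=\exp A_i$, $\rho_{\theta,X}(b_i)=\exp B_i$ and $\rho_{\theta,0}=\theta\circ\pi$. For $c\in\ker\pi$ we have, in the $C^1$ topology,
\begin{equation}\label{expansion}
\log\rho_{\theta,\varepsilon X}(c)=\varepsilon\lambda_c(\theta,X)+O(\varepsilon^2).
\end{equation}
The map $c\mapsto\lambda_c$ is a homomorphism $\ker\pi\to\g$. It satisfies $\lambda_{a_i}=A_i$, $\lambda_{b_i}=B_i$ and $\lambda_{\gamma c\gamma^{-1}}=\Ad\,\theta(\pi\gamma)\,\lambda_c$.\\

The two handles are collapsed to two points of $\Sigma_{g-2}$. Every homotopy class of paths between these points contains an embedded arc, as one sees by pushing an endpoint along a loop. For $u\in\{a_1,b_1\}$, $v\in\{a_2,b_2\}$ and $\gamma\in\Gamma_{g-2}$, a band sum of $u$ and $v$ along such an arc gives a simple closed curve $c\in\ker\pi$ with
$$\lambda_c=\lambda_u+\Ad\,\theta(\gamma)\,\lambda_v.$$
Its homology class is $[u]+[v]$, so it is non-separating. Let $\mathcal F$ consist of these curves together with $a_1,b_1,a_2,b_2$. Denote the Killing form by $(\cdot,\cdot)$ and put $q_c=(\lambda_c,\lambda_c)$. The span of the functions $q_c$, for $c\in\mathcal F$, contains $(A_1,A_1)$ and all the functions $(\lambda_u,\Ad\,\theta(\gamma)\lambda_v)$.

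\subsection{An infinitesimal rigidity lemma}

The next lemma is the first-order form of the classical fact that an irreducible representation is determined by one non-zero matrix coefficient.

\begin{lem}\label{rank}
If $(A_1,A_1)\neq0$ and $A_2\neq0$, then the differentials of the functions $q_c$, for $c\in\mathcal F$, span a space of dimension $16(g-1)$ at $(\theta_0,X)$.
\end{lem}

\begin{proof}
The space of pairs $(\theta,X)$ has dimension $16(g-1)+8$, and the functions $q_c$ are constant on the $G$-orbit of $(\theta_0,X)$, which has dimension $8$. We show that a tangent vector killed by all $dq_c$ is tangent to this orbit. A dot denotes the derivative along such a vector. Write $P=\Ad\,\theta$, extended to the real group ring of $\Gamma_{g-2}$.

Suppose that $P(r)A_2=0$ for some $r$ in the group ring. Differentiating $(A_1,P(\delta r)A_2)$ gives
$$\bigl(A_1,P(\delta)\,(P(r)A_2)^{\textstyle\cdot}\,\bigr)=0\qquad\text{for all }\delta\in\Gamma_{g-2}.$$
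By irreducibility, $(P(r)A_2)^{\textstyle\cdot}=0$. Hence the formula $M\bigl(P(r)A_2\bigr)=(P(r)A_2)^{\textstyle\cdot}$ defines an endomorphism $M$ of $\g$. It satisfies $\dot A_2=MA_2$ and
$$\dot P(\gamma)P(\gamma)^{-1}=M-P(\gamma)MP(\gamma)^{-1}.$$
The left-hand side lies in $\mathrm{ad}\,\g$. So the component of $M$ in a $G$-invariant complement of $\mathrm{ad}\,\g$ commutes with $P$, and it is a scalar $\mu$ by absolute irreducibility. After subtracting a vector tangent to the orbit, we have $M=\mu$. Then $\dot\theta=0$ and $\dot A_2=\mu A_2$.

Differentiating $(\lambda_u,P(\gamma)A_2)$ now gives $\dot\lambda_u=-\mu\lambda_u$ for $u=a_1,b_1$. Differentiating $(A_1,A_1)$ gives $\mu=0$. Finally, differentiating $(A_1,P(\gamma)B_2)$ gives $\dot B_2=0$.
\end{proof}

\subsection{Proof of Theorem \ref{B}}

\begin{proof}
Choose $X$ whose four entries are regular elliptic elements of $\g$. Their Killing norms are negative, so Lemma \ref{rank} applies. Let $\mathcal F_0\subset\mathcal F$ be a finite family containing $a_1,b_1,a_2,b_2$ whose differentials $dq_c$ already have rank $16(g-1)$.

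Multiplying $(A_2,B_2)$ by a positive number does not change this rank, because the span of these functions is generated by functions homogeneous in $(A_2,B_2)$. We choose the number so small that $\lambda_c$ is regular elliptic for every $c\in\mathcal F_0$.

Let $\rho=\rho_{\theta_0,\varepsilon X}$ with $\varepsilon>0$ small. It lies in $\X^*_\tau$. By (\ref{expansion}), each $\rho(c)$ with $c\in\mathcal F_0$ is regular elliptic, and the functions $(\log\rho(c),\log\rho(c))$ have differentials of rank $16(g-1)$. Near $\rho$, these are functions of the rotation numbers of the curves $c$. So the differentials of the rotation numbers span the cotangent space of $\X^*$ near $\rho$.

The complement of each $c\in\mathcal F_0$ has positive genus. By Lemma \ref{generic}, we can thus find a small ball $V$ of smooth points near $\rho$ which lies in every $E_{\{c\}}$. The vector fields generating the actions of the tori $\T_{\{c\}}$ span the tangent space at each point of $V$.

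Let $F$ be a bounded measurable function invariant under $\Mod$. By Proposition \ref{twist}, it is invariant under each $\T_{\{c\}}$. All its distributional derivatives therefore vanish on $V$, and $F$ is constant almost everywhere on $V$. Hence the action is ergodic on the open set $\Mod\cdot V$.
\end{proof}

\end{document}
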